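# Counting Edge Colorings within a Polylogarithm of Vizing's Bound

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the proper edge $q$-colorings of a simple graph with $n$ vertices and maximum degree $\Delta$ can be approximately counted, and sampled almost uniformly, in polynomial time whenever $q\ge\Delta+(\log n)^{C}$. Here $C$ is an absolute constant, and there is no restriction on the degree or the structure of the graph. Earlier algorithms for general graphs require at least $2\Delta$ colors, while with $\Delta$ colors the problem is NP-hard. Our Markov chain rotates colors along Vizing fans of logarithmic length. We establish a Bochner inequality for this chain on pseudorandom colorings, and then use Kempe changes and an eigenfunction decay estimate to show that the remaining colorings create no bottleneck.

## 1 Introduction

How many colors does it take before edge colorings become easy to count? For exact counting, extra colors do not help. Cai, Guo, and Williams [CGW14] proved that counting edge $q$-colorings is #P-hard over planar $r$-regular multigraphs for all $q\ge r\ge3$, and Cai and Govorov [CG21] established hardness for simple graphs. What remains is to approximate the count.

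The existence problem suggests where the boundary should lie. With $\Delta$ colors, deciding whether there is a coloring is NP-complete [Hol81, LG83], so there is no fully polynomial randomized approximation scheme (FPRAS) unless $\mathrm{NP}=\mathrm{RP}$. With $\Delta+1$ colors, a simple graph always has a coloring, and one can be found efficiently [Viz64].

Counting algorithms have needed twice as many colors. Wang, Zhang, and Zhang [WZZ24] proved that Glauber dynamics mixes rapidly with $(2+o(1))\Delta$ colors, and Haqi [Haq26] lowered this to $2\Delta+3$. Mizgerd's recent theorem on vertex colorings [Miz26], applied to the line graph, gives $q\ge2\Delta$. A deterministic algorithm is known for bounded degree and $q\ge3\Delta$ [CWZZ25]. Glauber dynamics cannot go further, because it can be reducible when $q<2\Delta$ (see [WZZ24]).

On trees, $\Delta+1$ colors suffice [DHP20, CCFV25]. Carlson, Chen, Feng, and Vigoda [CCFV25] asked whether general graphs admit any efficient sampler below $2\Delta$, or whether the problem is hard there. De Meyer, Kardoš, Lagoutte, and Perarnau [DKLP25] proposed a random walk aimed at this range.

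We show that a polylogarithmic number of spare colors is enough.

**Theorem 1.1.** *There is an absolute constant $C$ for which the following holds. Let $G$ be a simple graph with $n$ vertices and maximum degree $\Delta$, let $q\ge\Delta+(\log_2 n)^C$, and let $0<\varepsilon<1$. In time polynomial in $n$, $q$, and $1/\varepsilon$, a randomized algorithm can*

1. *estimate the number of proper edge $q$-colorings of $G$ within a factor $1\pm\varepsilon$, with probability at least $3/4$; and*
2. *output a proper edge $q$-coloring whose distribution is within total variation distance $\varepsilon$ of uniform.*

For example, if $\Delta\ge n^{\delta}$ for a fixed $\delta>0$, then $\Delta+(\log\Delta)^{O(1)}$ colors suffice. The theorem improves on $2\Delta$ only when $\Delta>(\log_2 n)^C$. We do not settle bounded degree or the case $q=\Delta+1$, and we make no attempt to optimize $C$.

Section 2 outlines the proof, and Section 3 defines the chain. Sections 4 and 5 describe typical colorings and construct a smooth cutoff around them. Sections 6 and 7 prove the Bochner inequality. Section 8 rules out bottlenecks, and Section 9 gives the algorithms.

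## 2 Proof Outline and Techniques

Suppose that each vertex misses $s$ colors. A typical edge then has about $s^2/q$ alternative colors, so almost all edges are individually frozen when $s\ll\sqrt q$. We therefore recolor several edges at a vertex simultaneously, as in Vizing's fans. A move consumes some *resources*, namely colored edges and missing colors, and releases others.

**Curvature from resources.** The discrete Bochner identity of Boudou, Caputo, Dai Pra, and Posta [BCDP06] reduces a spectral estimate to a study of the pairs of moves that fail to commute. Haqi [Haq26] applied this method to Glauber dynamics on line graphs. Our moves fail to commute only when they share a resource. If they rarely share two, then the conflicts contribute a sum of squares, one for each resource.

**Potentials.** To use these squares, we write the change of a function along a move as a sum of potentials, one for each resource, plus second differences. We obtain this representation by joining the two ends of the move to a common random coloring.

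**Pseudorandomness from symmetry.** Both steps require a pseudorandom coloring. We show, using Kempe changes and switchings, that pseudorandomness is typical under *every* measure that is nearly invariant under those operations.

**No second slow mode.** Curvature on typical colorings does not by itself prevent them from splitting into several clusters. We penalize atypical colorings and prove an Agmon-type decay estimate [Agm82]: a slow eigenfunction can be truncated to a much slower function. This gain pays for deleting an edge of the graph. Two slow modes would thus survive down to the empty graph, where there is only one.

## 3 Preliminaries

### 3.1 Parameters and Resources

If $q>4n$, then Jerrum's algorithm [Jer95] applies to the line graph. So we assume that $q\le4n$ and that $n$ is large. Put $\ell=\lceil\log_2 n\rceil$ and

$$\alpha=\ell^{-a_1},\quad s=\ell^{a_2},\quad t=s^{-1/5},\quad \eta=s^{-1/60},\quad \theta=e^{-\ell^6},\quad K=\ell^7 .$$

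Here $a_1=a_0+10$, where $a_0\ge0$ is the absolute constant in Proposition 6.1, and $a_2$ is an integer that is sufficiently large in terms of $a_1$. Implicit constants do not depend on $a_1$ or $a_2$. We take $C=3a_2+1$, so that $q-\Delta\ge s^3$.

Let $H$ be a spanning subgraph of $G$. Attach *dangling* edges, each having one endpoint, until every vertex has degree $q-s$. The edges of $H$ are called *real*. Let $\Omega_H$ be the set of proper $q$-colorings of all these edges, and let $\mu_H$ be the uniform distribution on it. Each coloring of $H$ has exactly $\prod_v(q-\deg_H v)!/s!$ extensions to $\Omega_H$.

Deleting a real edge $e=uv$ replaces it by two dangling edges $e_u$ and $e_v$. We identify $\Omega_H$ with the subset of $\Omega_{H-e}$ on which these two edges have the same color.

A *resource* is a colored edge $(e,c)$ or a *hole* $(v,c)$. We identify a coloring $\sigma$ with the set consisting of its colored edges and the holes $(v,c)$ for which $c$ is missing at $v$. Every vertex has $s$ holes. The *holder* of $c$ at $v$ is the unique resource of $\sigma$ at $v$ with color $c$.

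For a real vector $y$ indexed by resources, define $\operatorname{bias}(y)$ to be the maximum of

$$\Big|\sum_{w\in N_H(v)}\Big(\frac{y_{w,c}}s-\frac1q\Big)\Big|,\qquad 
\Big\|\Big(\frac{y_{w,c}}s-\frac1q\Big)_{w\in N_H(v),\,c\in[q]}\Big\|_{\rm op},\qquad
\frac1s\sum_c(y_{u,c}+y_{v,c}-1)_+ \tag{1}$$

over all vertices $v$, all colors $c$, and all real edges $uv$. This function is convex. Adding or removing one resource changes it by at most $1/s$. A coloring is *expanding* if its bias is at most $200\alpha$.

### 3.2 Walks and Moves

For a coloring $\sigma$ and a vertex $v$, define a $q\times q$ matrix by

$$P_v(x,y)=\begin{cases}\mathbf 1[(w,x)\in\sigma]/s&\text{if $y$ is the color of a real edge $vw$,}\\ 1/q&\text{otherwise.}\end{cases}$$

Its columns sum to $1$, so all entries of its positive powers are at most $1/s$. If $\sigma$ is expanding, then its rows sum to $1\pm O(\alpha)$ and $\|P_v-J/q\|_{\rm op}=O(\alpha)$, where $J$ is the all-ones matrix.

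A *walk at $v$* is a sequence of colors $x_0,\dots,x_m$ with positive *weight* $\prod_iP_v(x_{i-1},x_i)$. Step $i$ *uses* the holder of $x_i$. If that holder is a real edge $vw$, then the step also uses the *far hole* $(w,x_{i-1})$. A walk is *simple* if its colors are distinct, except that $x_m=x_0$ is allowed. A *strand* is a simple walk in which $x_1,\dots,x_m$ are all held by edges.

To *rotate* along a simple walk is to give the color $x_{i-1}$ to the holder of $x_i$, for every $i$. If the walk is closed or starts at a hole of $v$, then the result is a proper coloring. In that coloring, the reversed walk has the same weight.

There are three kinds of *moves* $\tau$ with *pivot* $v$. Each has a rate $\rho_\tau$.

- A *cycle* rotates along a closed strand of length $2\ell-1$ or $3\ell-1$, taken up to cyclic shift. Its rate is $q$ times its weight.
- A *path* rotates along a strand of length $2\ell$ that starts at a hole of $v$. Its rate is its weight.
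- A *swap* gives a missing color to a dangling edge at $v$. Its rate is $1/s$.

A move replaces a set $\operatorname{in}(\tau)$ of at most $6\ell$ resources by a set $\operatorname{out}(\tau)$. It can be applied to any coloring that contains $\operatorname{in}(\tau)$. Its inverse is a move of the same rate, and moves with disjoint input sets commute. We write $\tau\sigma$ or $\sigma+\tau$ for the result. Sums over $\tau$ range over the applicable moves unless stated otherwise. Put

$$\partial_\tau F(\sigma)=F(\tau\sigma)-F(\sigma),\qquad LF=\sum_\tau\rho_\tau\partial_\tau F,\qquad \mathcal E(F)=\frac12\sum_{\sigma,\tau}\rho_\tau(\partial_\tau F)^2 .$$

Norms of functions refer to counting measure. The operator $L$ is symmetric, and $\mathcal E(F)=\langle F,-LF\rangle$.

The chain generated by $L$ is easy to simulate. Since $P_v$ is column-stochastic, a walk ending at a given color can be generated backward with probability equal to its weight. For each vertex and final color, propose walks at rate $q/m$ for each cycle length $m$, and at rate $1$ for paths. Discard the proposals that are not moves. Together with the swaps, the total proposal rate is $O(nq^2)$.

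**Lemma 3.1.** *Let $M_1,\dots,M_k$ be nonnegative $q\times q$ matrices whose row and column sums are $1\pm O(\alpha)$ and which satisfy $\|M_i-J/q\|_{\rm op}=O(\alpha)$. If $\ell/2\le k\le3\ell$, then every entry of their product is $(1\pm O(\ell\alpha))/q$.*

*Proof.* Let $u_0$ be a standard basis vector. Let $m_j$ be the mean entry of $u_j$, and put $w_j=u_j-m_j\mathbf 1$ and $u_{j+1}=M_{k-j}w_j$. Then

$$M_1\cdots M_ku_0=\sum_{j<k}m_jM_1\cdots M_{k-j}\mathbf 1+u_k. \tag{2}$$

We have $q|m_{j+1}|=O(\alpha)\|w_j\|_1$ and $\|w_{j+1}\|_1\le(1+O(\alpha))\|w_j\|_1$. Hence $m_0=1/q$, and $m_j=O(\alpha/q)$ for $j\ge1$. Also $\|u_{j+1}\|_2=O(\alpha)\|u_j\|_2$, so $\|u_k\|_2\le\alpha/q$. ∎

**Lemma 3.2.** *Let $\sigma$ be expanding and let $\ell\le m\le3\ell$. Choose a walk of length $m$ from $x$ to $y$ at $v$, with probability proportional to its weight. Then*

1. *it fails to be simple with probability $O(\ell^2/s)$;*
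2. *it uses any specified resource, other than the holder of $y$, with probability $O(\ell/s)$;*
3. *it has an interior color that is missing at $v$ with probability $O(\ell\alpha)$.*

*The first two assertions need only the first two bounds in* (1).

*Proof.* The total weight is $(1\pm O(\ell\alpha))/q$. A repeated color splits the walk into a loop and a shorter walk from $x$ to $y$. A prescribed interior color splits it into two walks. In either case, the longer part contributes at most $2/q$ and the other at most $1/s$. Using a specified resource at a specified step prescribes an interior color, because $H$ is simple. This proves the first two assertions.

If $b$ is missing at $v$, then $P_v^i(x,b)\le2/q$. So it suffices to show that $\sum_{b\text{ missing}}P_v^j(b,y)=O(\alpha)$ for $1\le j\le 3\ell$. For $j=1$, this follows from the third bound in (1) and from $s/q\le\alpha$. For $j\ge2$, use (2), in which $\|u_1\|_2=O(s^{-1/2})$. The sum is at most $O(s/q)+\sqrt s\,\|u_j\|_2=O(\alpha)$. ∎

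Summing over the position of a resource in a move gives the following bounds in an expanding coloring:

$$\sum_{\tau:\,r\in\operatorname{in}(\tau)}\rho_\tau=\begin{cases}O(\ell)&\text{if $r$ is a colored edge,}\\ O(\ell q/s)&\text{if $r$ is a hole.}\end{cases}\tag{3}$$

Indeed, a far hole forces a step of weight $1/s$ at one of at most $q$ pivots.

### 3.3 Two Cited Inequalities

**Talagrand's inequality** [Tal95]. If $f$ is convex and $\lambda$-Lipschitz on $[0,1]^N$, and $\xi$ has independent coordinates in $\{0,1\}$, then $\Pr(|f(\xi)-\mathbb Ef(\xi)|\ge u)=O(e^{-\Omega(u^2/\lambda^2)})$.

**The Bilu–Linial lemma** [BL06, Lemma 3.3, applied to the symmetric dilation]. Suppose that every row and column of a real matrix $A$ has $\ell_1$-norm at most $3$. If $0<\beta<1/2$ and $|\mathbf 1_S^TA\mathbf 1_T|\le\beta\sqrt{|S||T|}$ for all $S,T$, then $\|A\|_{\rm op}=O(\beta\log(1/\beta))$.

## 4 Typical Colorings

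For sets $S$ and $y$ of resources, define the *codegree*

$$Q_S(y)=\sum_{\tau:\ S\subseteq\operatorname{in}(\tau)\subseteq S\cup y}\rho_\tau ,$$

where $\tau$ ranges over all moves of $H$. Let $\mathcal A$ be the family of sets $y$ with $Q_S(y)\le t^{|S|}$ whenever $|S|\ge2$. It is closed under taking subsets. A coloring is *typical* if it belongs to $\mathcal A$ and has bias at most $\alpha$. Let $\mathcal B$ be the set of atypical colorings.

A *Kempe change* exchanges two colors on one connected component of the edges having those colors. Write $\sigma\sim\sigma'$ if the two colorings differ by a Kempe change or differ on at most $3\ell$ edges. This graph has maximum degree $e^{O(\ell^2)}$. For a probability measure $\nu$ on $\Omega_H$, put

$$d(\nu)=e^{-s^{1/5}}+\sum_{\sigma\sim\sigma'}|\nu(\sigma)-\nu(\sigma')|.$$

**Proposition 4.1.** *For every $\nu$ and every integer $k$ with $\ell^3\le k\le\ell^8$,*

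$$\nu(\mathcal B)\le2^{-k/2}+e^{O(k\ell^2)}d(\nu).$$

We first control the holes, and then all small sets of resources.

**Lemma 4.2.** *Except with $\nu$-probability $n^{O(1)}d(\nu)$, the first two expressions in* (1) *are everywhere at most $\alpha/2$.*

*Proof.* To *shuffle* two colors, perform a Kempe change on each of their components independently with probability $1/2$. Let $\phi$ be a nonnegative function on holes, and let $\bar\phi$ be obtained by averaging $\phi$ over these two colors at each vertex. Every component changes at most two holes. The Cauchy–Schwarz inequality therefore shows that the shuffled coloring $\sigma'$ satisfies

$$\mathbb E\prod_{\text{holes }h\in\sigma'}\sqrt{\phi(h)}\le\prod_{\text{holes }h\in\sigma}\sqrt{\bar\phi(h)}.$$

Averaging a random pair of coordinates multiplies the expected squared distance of a vector from its mean by $1-1/(q-1)$. So there is a sequence of $n^{O(1)}$ pairs whose averaging matrices have a product with all entries at most $(1+1/(ns))/q$. After the corresponding shuffles, from any initial coloring,

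$$\mathbb E\prod_h\sqrt{\phi(h)}\le2\prod_w\Big(\frac1q\sum_c\phi(w,c)\Big)^{s/2}.$$

Let $S\subseteq N_H(v)$ and $T\subseteq[q]$. Let $X$ count the holes in $S\times T$, and put $\bar X=s|S||T|/q$. The last inequality gives $\mathbb Ee^{\lambda X}\le2\exp((e^{2\lambda}-1)\bar X/2)$ for all real $\lambda$. Taking $\beta=s^{-1/4}$ and $\lambda=\pm\beta/4$, we obtain

$$\Pr(|X-\bar X|\ge\beta N)\le4e^{-\beta^2N/8}\qquad\text{for all }N\ge\bar X .$$

With $S=N_H(v)$, $|T|=1$, and $N=s$, this bounds the first expression in (1) by $\beta$.

Next take $N=s\sqrt{|S||T|}$ for all pairs with $\beta^2\le|S|/|T|\le\beta^{-2}$. The exponent is at least $s^{1/4}\max(|S|,|T|)/8$, which permits a union bound. For the other pairs, the row and column sums give

$$|X-\bar X|/s\le3\min(|S|,|T|)\le3\beta\sqrt{|S||T|}.$$

The Bilu–Linial lemma now bounds the second expression in (1) by $\alpha/2$. The total failure probability is at most $e^{-s^{1/5}}$.

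Finally, the shuffles are a composition of $n^{O(1)}$ kernels, each of which applies an involution along edges of $\sim$ with probability $1/2$. Thus they change $\nu$ by at most $n^{O(1)}d(\nu)$ in total variation. ∎

Put $\pi_r=(1+1/\ell)/q$ for a colored edge $r$, and $\pi_r=(1+1/\ell)s/q$ for a hole $r$.

**Lemma 4.3.** *If $|Y|\le\ell^{10}$, then $\nu(Y\subseteq\sigma)\le\prod_{r\in Y}\pi_r+n^{O(1)}d(\nu)$.*

*Proof.* Fix $r\in Y$, with color $c$ and at a vertex $v$. Let $\sigma\supseteq Y$ satisfy the bounds of Lemma 4.2. Consider the simple closed walks of length $\ell$ from $c$ at $v$ that use no resource of $Y-r$. Their total weight is at least $(1-O(\ell\alpha))/q$. Rotating along one of them gives a coloring $\sigma'\sim\sigma$ that contains $Y-r$.

The first step of the reversed walk returns $c$ to its old holder. For a given $\sigma'$, the reversed walks therefore have total weight at most $(1+O(\ell\alpha))/q$ times

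- $s/q$, if $r$ is a hole;
- $1/q$, if $r$ is a dangling edge;
- $\mathbf 1[(w,c)\in\sigma']/s$, if $r$ is a real edge $vw$.

Count these switchings with respect to $\nu$. Replacing $\nu(\sigma)$ by $\nu(\sigma')$, and discarding the exceptional colorings, costs $n^{O(1)}d(\nu)$. In the third case, apply the first case to the new hole $(w,c)$. In every case,

$$\nu(Y\subseteq\sigma)\le\pi_r\,\nu(Y-r\subseteq\sigma)+n^{O(1)}d(\nu).$$

Now iterate. ∎

*Proof of Proposition 4.1.* By Lemma 4.3, the endpoints of a given real edge have $k$ common missing colors with probability at most $(4s^2/q)^k+q^kn^{O(1)}d(\nu)$. This handles the third expression in (1).

For the codegrees, put $\bar Q_S=\sum_{\tau:\,S\subseteq\operatorname{in}(\tau)}\rho_\tau\prod_{r\in\operatorname{in}(\tau)\setminus S}\pi_r$, summing over all moves of $H$. We claim that

$$\bar Q_S\le\big(O(\ell)s^{-1/4}\big)^{|S|}\qquad(|S|\ge2).\tag{4}$$

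This is immediate for the contribution of swaps. Represent a cycle or a path by its sequence of *nodes* $x_0,e_1,x_1,\dots,e_m,x_m$, with a *link* between consecutive nodes. A path has one more link, from its pivot to $x_0$. Each resource corresponds to a link. Up to an overall constant factor, and the factor $q$ in the rate of a cycle, the links contribute as follows.

| Link | In $S$ | Not in $S$ |
|---|---|---|
| $x_{i-1}$ to $e_i$ | $1/s$ | $1/q$ |
| $e_i$ to $x_i$ | $1$ | $1/q$ |
| pivot to $x_0$ | $1$ | $s/q$ |

Fix the pivot, the kind of move, and the positions of the members of $S$. There are $O(\ell)^{|S|}$ choices of kind and positions. The nodes incident with $S$ are then determined, and every other node has at most $q$ values.

Suppose that $S$ contains $h$ far holes and forms $j\ge1$ arcs of consecutive links. The sum over the remaining nodes is $O(q^{1-j}s^{-h})$. If $S$ consists of far holes, then $j=h=|S|$ and there are at most $q$ pivots, for a total of $O(s^{-|S|})$. Otherwise there are at most two pivots, and $|S|\le2h+j$ gives $h+j-1\ge|S|/4$. The only remaining case is that $S$ comprises all links of a cycle. Then the rate is $qs^{-|S|/2}\le s^{-|S|/4}$. This proves (4).

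In particular, $\emptyset\in\mathcal A$. Expand $Q_S(\sigma)^k$ as a sum over $k$ moves and apply Lemma 4.3. Sum over one move at a time, according to its overlap with the at most $6\ell k$ resources already chosen. By (4), each of these sums is at most

$$\big(O(\ell)s^{-1/4}\big)^{|S|}\big(1+O(\ell)s^{-1/4}\big)^{6\ell k}\le t^{|S|}/2 .$$

There are $e^{O(\ell^2)}$ moves, so $\mathbb E_\nu Q_S^k\le(t^{|S|}/2)^k+e^{O(k\ell^2)}d(\nu)$. Apply Markov's inequality and a union bound over the $e^{O(\ell^2)}$ relevant sets $S$. ∎

## 5 A Smooth Cutoff

Identify sets of resources with their indicator vectors, and define the convex function

$$f(y)=\max\big\{\operatorname{bias}(y)/\alpha,\ s^{-1/50}\operatorname{dist}(y,\operatorname{conv}\mathcal A)\big\},$$

where the distance is Euclidean. Let $\varphi$ be $0$ on $[0,10]$, $1$ on $[20,30]$, and $-1$ on $[40,\infty)$, interpolated linearly in between. Given a set $y$, form $\xi$ by deleting each element independently with probability $\alpha$. Put

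$$\Phi(y)=\mathbb Ef(\xi),\qquad\chi(y)=\mathbb Ee^{K\varphi(f(\xi))}.$$

Call a coloring *good* if $\Phi\le100$, and *inner* if $\Phi\le50$. For a fixed coloring $\sigma$, define $\hat\chi(U)$ by

$$\chi(\sigma\setminus A)=\sum_{U\subseteq A}\hat\chi(U)\qquad(A\subseteq\sigma).$$

Thus $\hat\chi(\emptyset)=\chi(\sigma)$.

**Lemma 5.1.**

1. *Changing $O(\ell^2)$ resources changes $\Phi$ and $\log\chi$ by $o(1)$.*
2. *Typical colorings have $\Phi\le5$.*
3. *Good colorings have bias at most $110\alpha$, and satisfy $Q_S\le4t^{|S|}$ whenever $|S|\ge2$.*
4. *If $\sigma$ is not inner, then $\chi(\sigma)\le2e^{-K}$. If $\sigma$ is good, then $\chi(\sigma)$ is within a factor $2$ of $e^{K\varphi(\Phi(\sigma))}$, and*

$$\sum_{U\ne\emptyset}\alpha^{|U|}\hat\chi(U)^2\le\eta^2\chi(\sigma)^2.\tag{5}$$

*Proof.* One resource changes $f$ by at most $s^{-1/50}$. This gives the first assertion.

If $\sigma$ is typical, then $\xi\in\mathcal A$. Except with probability $e^{-\Omega(\alpha s)}$, the deleted holes contribute at most $2\alpha$ to each row and column sum of each matrix in (1). Then $\operatorname{bias}(\xi)\le3\alpha$, and the second assertion follows.

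If $\sigma$ is good, then $f((1-\alpha)\sigma)\le100$ by Jensen's inequality. The bound on the bias follows directly from (1). Moreover, there is a random $y\in\mathcal A$ that omits each $r\in\sigma$ with probability at most $\alpha+z_r$, where $z\ge0$ and $\|z\|_2\le100s^{1/50}$.

Suppose that $S$ is maximal subject to $|S|\ge2$ and $Q_S(\sigma)>4t^{|S|}$. The numbers $Q_{S+r}(\sigma)$, for $r\in\sigma\setminus S$, are each at most $tQ_S(\sigma)$, and their sum is at most $6\ell Q_S(\sigma)$. A union bound within each move gives

$$\mathbb EQ_S(y)\ge Q_S(\sigma)\big(1-6\ell\alpha-\|z\|_2\sqrt{6\ell t}\,\big)>t^{|S|}.$$

This contradicts $y\in\mathcal A$ and proves the third assertion.

For the last assertion, first suppose that some color is missing at more than $3s$ neighbors of a vertex. Then $f(\xi)\ge1/\alpha$ except with probability $e^{-\Omega(s)}$. So $\sigma$ is not good and $\chi(\sigma)\le2e^{-K}$.

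Otherwise $f$ is $s^{-1/50}$-Lipschitz on $[0,1]^\sigma$. Talagrand's inequality gives the stated estimates for $\chi(\sigma)$. For good $\sigma$, it also shows that $Z=e^{K\varphi(f(\xi))}$ has variance $O(K^2s^{-1/25})\chi(\sigma)^2\le\eta^2\chi(\sigma)^2$.

The variables $\zeta_r=(1-\xi_r)/\alpha-1$ are independent, with mean zero and variance at most $1/\alpha$. Conditioning on the deletion of $A$ multiplies the measure by $\prod_{r\in A}(1+\zeta_r)$. Hence $\hat\chi(U)=\mathbb E[Z\prod_{r\in U}\zeta_r]$, and (5) is Bessel's inequality. ∎

Fix a real function $F$ on $\Omega_H$. Write $\chi_\tau=\chi(\sigma\setminus\operatorname{in}(\tau))$, which has the same value at both ends of a move. Define

$$\mathcal E_\chi=\frac12\sum_{\sigma,\tau}\rho_\tau\chi_\tau(\partial_\tau F)^2,$$

$$\mathcal H=\sum_\sigma\ \sum_{\operatorname{in}(\tau)\cap\operatorname{in}(\tau')=\emptyset}\rho_\tau\rho_{\tau'}\,\chi\big(\sigma\setminus(\operatorname{in}(\tau)\cup\operatorname{in}(\tau'))\big)(\partial_\tau\partial_{\tau'}F)^2 .$$

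The symbol $\omega$ denotes any quantity bounded by $n^{O(1)}e^{-K}\|F\|^2$. The total rate is polynomial, so colorings that are not inner contribute only $\omega$ to these sums.

## 6 Potentials

**Proposition 6.1.** *There is an absolute constant $a_0$ with the following property. For every $F$, there are numbers $p_r(\sigma)$, defined for $r\in\sigma$ and vanishing unless $\sigma$ is good, such that the residuals*

$$R_\tau(\sigma)=2\partial_\tau F(\sigma)-\sum_{r\in\operatorname{in}(\tau)}p_r(\sigma)+\sum_{r\in\operatorname{out}(\tau)}p_r(\tau\sigma)$$

*satisfy*

$$\sum_\sigma\chi(\sigma)\sum_rp_r(\sigma)^2\le\ell^{a_0}\mathcal E_\chi,\qquad \sum_{\sigma,\tau}\rho_\tau\chi_\tau R_\tau^2\le\ell^{a_0}(\mathcal H+\alpha\mathcal E_\chi)+\omega .$$

All colorings in the construction below are within $O(\ell^2)$ resources of the starting coloring. Their values of $\chi$ are therefore comparable. They are all expanding if we start from a good coloring, and they are all good if we start from an inner one.

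### 6.1 A Common Destination

Fix an inner coloring $\sigma$ and a move $\tau$. The *near side* of $\tau$ consists of its pivot. The *far side* consists of the other endpoints of its real edges. Each hole of $\operatorname{in}(\tau)$ lies on exactly one side. We perform the following construction once for each side.

A *slot* is a pair $(x,c)$ such that $x$ is on the chosen side and the holder of $c$ at $x$ belongs to $\operatorname{in}(\tau)$. The slots of $(\sigma,\tau)$ are also the slots of $(\tau\sigma,\tau^{-1})$. We choose these objects, in which all strands have length $\ell$.

- For each slot $(x,c)$, a *tail*: a strand at $x$ whose first color is held by an edge. That edge is the *junction*, and we count it among the resources of the tail.
- For each slot $(x,c)$, a *head*: a strand at $x$ from $c$ to the color of its junction.
- For each edge $e$ of $\tau$ with an endpoint $x$ on the chosen side, a color $b_e$ missing at $x$, and two strands starting at $b_e$. The *inlet* ends at $\sigma(e)$. The *shortcut* ends at the junction of the slot $(x,\sigma(e))$.
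- On the far side, for each dangling edge $e$ of $\tau$, a color $b_e$ missing at the pivot.

Apart from the prescribed final edges of the strands, these objects must use pairwise disjoint resources of $\sigma\setminus\operatorname{in}(\tau)$. This set equals $\tau\sigma\setminus\operatorname{out}(\tau)$. Thus the same tails, heads, and inlets serve for $\tau\sigma$. Only the shortcuts change, because the edges of $\tau$ occupy different slots there.

We make the choices in four stages:

1. the colors $b_e$ at vertices of the chosen side;
2. the tails;
3. the shortcuts for $\sigma$ and, independently, those for $\tau\sigma$;
4. everything else.

Within each stage, holes are uniform and strands have probability proportional to their weights. They are independent, conditioned on the required disjointness from each other and from earlier choices. The two families of shortcuts need not avoid each other.

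By Lemmas 3.1 and 3.2, the probability of any outcome for the objects belonging to $\sigma$ is at most $1+O(\ell^2\alpha)$ times the product of

$$\frac1s\ \text{ for each }b_e,\qquad\frac{\text{weight}}q\ \text{ for each tail},\qquad q\cdot\text{weight}\ \text{ for each other strand}.\tag{6}$$

Both ends of a tail are free, so a random tail uses any given resource with probability $O(\ell/q)$. Consequently, the conditioning in stage 2 excludes an event of probability only $O(\ell^4/q)$.

The objects define three families of moves.

- The path $A_e$ follows the shortcut of $e$ and then its tail.
- For a hole $h\in\operatorname{in}(\tau)$ on the chosen side, the path $B_h$ follows the head and then the tail of the slot $h$.
- The cycle $C_e$ is applicable after $A_e$. It follows the inlet of $e$, then the head of its slot, and then returns backward along the shortcut. Its length is $3\ell-1$.

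The net effect of $A_e$ and $C_e$ is to rotate along the inlet, the head, and the tail. For a dangling edge on the far side, there is no $A_e$, and $C_e$ is the swap that gives $e$ the color $b_e$.

Apply all the moves $A_e$, then all the $B_h$, and then all the $C_e$. Within each family, use their order along $\tau$. In the resulting coloring, each edge of $\tau$ has been recolored through its inlet or by a swap, and every head and tail has been rotated. **The corresponding moves from $\tau\sigma$ reach the same coloring.**

The tails at a vertex are exchangeable. Hence the family $(A_e)$ has the same distribution on the two routes. These moves also commute with $\tau$.

For each hole $h$ on the chosen side, choose an edge of $\tau$ at the same vertex, and call its move $A_e$ the *partner* $A_h$ of $B_h$. Put

$$X_e=F(\sigma+A_e+C_e)-F(\sigma+A_e),\qquad X_h=F(\sigma+A_h+B_h)-F(\sigma+A_h).$$

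Define $X'_e$ and $X'_h$ in the same way on the route from $\tau\sigma$. Telescope along both routes and take expectations. We obtain

$$\partial_\tau F(\sigma)=\sum\mathbb EX_e+\sum\mathbb EX_h-\sum\mathbb EX'_e-\sum\mathbb EX'_h+\text{(error)},\tag{7}$$

where the error is a signed sum of $O(\ell^2)$ expected second differences. They have three types.

- **Type I.** The pair $(\tau,A_e)$. These terms arise when we compare the total increments of the two families $(A_e)$.
- **Type II.** The pair consisting of $C_e$ and an earlier move other than $A_e$.
- **Type III.** The pair consisting of $B_h$ and an earlier move other than $A_h$.

For Types II and III, we obtain the terms by removing the earlier moves one at a time, in reverse order. Each second difference is thus evaluated at a coloring $\sigma^*$ reached by an initial segment of the route, together with $A_e$ or $A_h$ if it is needed. In Type I, $\sigma^*$ is reached by an initial segment of the family $(A_e)$.

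### 6.2 Counting Histories

Give each pair $(\sigma,\tau)$ the mass $\rho_\tau$, distributed over the outcomes according to their probabilities.

**Lemma 6.2.** *Fix a coloring $\sigma^*$ and moves $M,M'$. The total mass with which $\partial_M\partial_{M'}F(\sigma^*)$ occurs in* (7) *is at most $\ell^{O(1)}\rho_M\rho_{M'}$.*

*Proof.* By symmetry, it suffices to consider the route from $\sigma$. Fix the side, the kind of $\tau$, and the positions of the two moves in the route. There are $\ell^{O(1)}$ such choices. Write $P^*_x$ for the matrices of $\sigma^*$.

We first fix $\tau$ and sum (6) over the objects. Together with $\sigma^*$, these determine $\sigma$. A strand that has not been rotated is a walk in $\sigma^*$. One that has been rotated is a walk in $\sigma^*$ when read backward. Up to factors $1+O(\ell\alpha)$, we have the following contributions.

- An inlet, head, or shortcut with prescribed end colors contributes $1$.
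- An unrotated tail contributes $1$.
- A rotated tail contributes $s/q^2$ for each original junction color, since its reversal starts at one of $s$ holes. Its total contribution is $s/q$.
- The color $b_e$ has $s$ possible values before $A_e$ is applied, and at most $q$ afterward.

After $C_e$ is applied, the first step of the reversed inlet is prescribed. This gives the following upper bounds, in which $c=\sigma(e)$.

| Objects belonging to | Moves applied | Contribution |
|---|---|---|
| edge $e$, at $x$ | none, or only $A_e$ | $\mathbf 1[\sigma^*(e)=c]$ |
| edge $e$, at $x$ | $A_e$ and $C_e$ | $P_x^*(c,\sigma^*(e))$ |
| hole $h$ | none | $\mathbf 1[h\in\sigma^*]$ |
| hole $h$ | $B_h$ | $s/q$ |

On the far side, the second entry is $\mathbf 1[(v,c)\in\sigma^*]/s$, where $v$ is the pivot. This formula also holds for dangling edges.

Prescribing an unapplied move $A_e$, $B_h$, or $C_e$ multiplies the relevant entry by $\rho_{A_e}/s$, $\rho_{B_h}$, or $\rho_{C_e}$, respectively. The first two factors, and the factor for a swap, follow at once from (6).

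For a cycle $C_e$, the move and the edge $e$ determine $b_e$, the inlet, the head, and all but the last step of the shortcut. Let $z$ and $y$ be the original and current colors of the junction. The product of the three weights is $(\rho_{C_e}/q)P_x^*(z,y)$. Summing over $z$ and the tail gives

$$\frac1s\cdot\frac s{q^2}\cdot q^3\cdot\frac{\rho_{C_e}}q=\rho_{C_e}.\tag{8}$$

This already proves the lemma for Type I, where $\tau$ is prescribed. For the other types, it remains to sum $\rho_\tau$ times the table entries over $\tau$.

Let $\tau$ be a cycle or path with pivot $v$, colors $x_0,\dots,x_m$, and edges $e_1,\dots,e_m$. After summation over $e_i$, step $i$ contributes a matrix in $(x_{i-1},x_i)$.

- On the near side, it is at most $P_v^*$ before $C_{e_i}$ is applied, and at most $P_v^*(P_v^*)^T$ afterward.
- On the far side, it is at most $P_v^*$ before the move $B$ for its far hole is applied, and at most $J/q$ afterward. Once $C_{e_i}$ is also applied, it is at most the stochastic matrix with entries $\mathbf 1[(v,x_i)\in\sigma^*]/s$.

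A dangling step has weight $1/q$, so it obeys these bounds as well. The starting hole of a path or swap contributes at most $1$ for each color, and at most $s$ in total.

*Type II.* The move $C_e$ leaves $O(\ell)$ choices for $e$ and the pivot, and $e$ has its original color in $\sigma^*$. We show that the sum over $\tau$ through $e$ is $O(1)$. This is clear for swaps.

On the near side, and on the far side when no move $C$ has been applied, every step matrix satisfies the hypotheses of Lemma 3.1. For a cycle, that lemma cancels the factor $q$ in the rate. For a path, use column sums before $e$ and row sums after $e$.

In the remaining case we are on the far side and all moves $B$ have been applied. The step at $e$ contributes $1/q$, and all other steps have row sums at most $1$. Again the sum is $O(1)$.

*Type III.* No move $C$ has been applied. On the near side, $\tau$ is a path with prescribed starting hole, so the row sums give $O(1)$.

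On the far side, $B_h$ prescribes the far hole $h$ at some step $i$. The other move belongs to a step $j\ne i$. If it is a move $B$, then it prescribes the far hole $h'$ at step $j$. If it is a move $A$, then its extra factor $1/s$ pays for choosing $h'$. So we may fix both $h$ and $h'$.

If no move $B$ has been applied, then $\tau$ is applicable to $\sigma^*$. The sum is at most $Q_{\{h,h'\}}(\sigma^*)\le1$.

Otherwise $2\le j<i$, and steps $1,\dots,j-1$ are bounded by $J/q$. The steps outside the interval $[j,i]$ then contribute $O(1)$, including the factor $q$ for a cycle. The steps in $[j,i]$ form a strand of $\sigma^*$ whose first color is held by an edge.

If this strand has length at least $\ell$, then each of the at most $q$ possible pivots contributes $O(1/q)$. If it is shorter, then Lemma 3.2 completes it to cycles of length $3\ell-1$ whose total rate is at least half its weight. The total weight of these strands, over all pivots, is therefore at most $2Q_{\{h,h'\}}(\sigma^*)\le1$. ∎

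It follows that the squared errors in (7), summed with weights $\rho_\tau\chi_\tau$, contribute at most $\ell^{O(1)}\mathcal H$.

### 6.3 Removing the Dependence on the Move

*Proof of Proposition 6.1.* The expectations in (7) still depend on $\tau$. For every good $\sigma$, we replace them by expectations in *reference experiments* that involve only one resource.

For an edge $e$ and an endpoint $x$, choose only the objects belonging to $e$, in the same order as before and with $\operatorname{in}(\tau)$ replaced by $\{(e,\sigma(e))\}$. For the absent endpoint of a dangling edge, choose a uniform swap. Let $p_{(e,\sigma(e))}(\sigma)$ be the sum of the expectations of $X_e$ at the two ends.

For a hole $h=(x,c)$, choose a uniform missing color $b\ne c$ and two disjoint tails at $x$. Call these choices the *frame*. Then choose a shortcut from $b$ to the first tail and a head from $c$ to the second, subject to the same disjointness as before. They define $A_h$ and $B_h$. Let $p_h(\sigma)$ be the expectation of $X_h$.

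Below, $\mathbb E$ refers to the reference experiments. The table and (8) show that each increment $\partial_MF(\sigma^*)$ occurs in them with total mass $O(\ell)\rho_M$. Thus

$$\sum_{\sigma\text{ good}}\chi(\sigma)\Big(\sum_{e,x}\mathbb EX_e^2+\sum_h\mathbb EX_h^2\Big)=O(\ell)\,\mathcal E_\chi.\tag{9}$$

This proves the first bound of the proposition. The same calculation without $\chi$ gives $\sum_{\sigma,r}p_r(\sigma)^2=O(\ell)\mathcal E(F)$. Colorings that are not inner therefore contribute only $\omega$ to the residual bound.

If one distribution has density at most $1+\gamma$ with respect to another, then the two means of a variable $X$ differ by at most $\sqrt{\gamma\,\mathbb EX^2}$, where $\mathbb E$ refers to the latter distribution. By (6), the actual distribution of the objects for one resource has density at most $1+O(\ell^2\alpha)$ with respect to its reference distribution. For edges, (3) and (9) show that the total squared replacement error is $\ell^{O(1)}\alpha\mathcal E_\chi$.

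Holes need a finer argument because of the factor $q/s$ in (3). Write

$$X_h=Y_h+Z_h,\qquad Y_h=\mathbb E[X_h\mid\text{frame}].$$

The actual distribution of the frame has density at most $1+O(\ell^4/q)$ with respect to the reference distribution. Indeed, the color $b$ is exactly uniform, and only stage 2 affects the tails. The squared replacement error is therefore

$$O(\ell^4/q)\,\mathbb EY_h^2+O(\ell^2\alpha)\,\mathbb EZ_h^2 .$$

By (3) and (9), the first term contributes $\ell^{O(1)}\mathcal E_\chi/s$. For the second, we claim that

$$\frac qs\sum_{\sigma\text{ good}}\chi(\sigma)\sum_h\mathbb EZ_h^2=O(\ell)\,\mathcal E_\chi .\tag{10}$$

Fix the frame. Any two choices of the shortcut and head are both disjoint from a third, random choice with probability at least $1/2$. So the conditional variance of $X_h$ is at most a constant times its mean squared difference over disjoint pairs of choices.

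For a disjoint pair, replacing one rotated shortcut or head by the other is a cycle $M$ of length $2\ell-1$. The difference of the two values of $X_h$ is a sum of three increments along such cycles. Fix $M$, the coloring $\sigma^*$ at which it is applied, and one of the $O(\ell)$ positions of its junction. As in (8), the two strands and their tail contribute

$$\frac s{q^2}\cdot q^2\cdot\frac{\rho_M}q=\frac sq\,\rho_M .$$

If $M$ replaces the head, then $h$ is determined, and the objects of $A_h$ contribute $O(1)$.

If $M$ replaces the shortcut, then $b$ is determined and contributes $O(1/s)$. The sum over $h$ and the objects of $B_h$ is $O(s)$: there are $s$ choices of $h$ if $B_h$ is unapplied, and $q$ choices, each contributing $s/q$, if it is applied.

In both cases the total mass is $O(\rho_M)$ after multiplication by $q/s$. This proves (10).

Finally, add (7) over the two sides of $\tau$. Each hole occurs once, and each edge occurs once for each end. The residual $R_\tau$ is the sum of the second-difference errors and the replacement errors. The Cauchy–Schwarz inequality completes the proof. ∎

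## 7 A Weighted Bochner Inequality

For $S\subseteq\sigma$, put

$$L_S=\sum_{\tau:\,S\subseteq\operatorname{in}(\tau)}\rho_\tau\partial_\tau F(\sigma),\qquad N(\sigma)=\sum_{S\ne\emptyset}\Lambda^{|S|}L_S^2,\qquad\Lambda=1+4/\alpha .$$

In particular, $L_\emptyset=LF(\sigma)$. Let $\mathcal N=\sum_{\sigma\text{ good}}\chi(\sigma)N(\sigma)$ and $D=\alpha^{-2}$.

**Proposition 7.1.** *For every $F$,*

$$\mathcal E_\chi+\mathcal N\le D\sum_\sigma\chi(\sigma)(LF(\sigma))^2+\omega .$$

*Proof.* Let $\mathcal R=\sum_{\sigma\text{ good}}\chi\sum_rL_{\{r\}}^2$. For good $\sigma$ and $|S|\ge2$, the codegree bound gives

$$L_S^2\le4t^{|S|}\sum_{\tau:\,S\subseteq\operatorname{in}(\tau)}\rho_\tau(\partial_\tau F)^2 .$$

Hence the terms with $|S|\ge2$ contribute $O((\ell\Lambda t)^2)\mathcal E_\chi=o(\eta)\mathcal E_\chi$ to $\mathcal N$. In particular,

$$\mathcal N\le\Lambda\mathcal R+o(\eta)\mathcal E_\chi.\tag{11}$$

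Two moves with disjoint inputs span a square. Summing $\partial_\tau F\,\partial_{\tau'}F$ over its four corners, with the moves inverted as appropriate, gives $(\partial_\tau\partial_{\tau'}F)^2$. The set of resources outside both inputs is the same at all four corners. This yields the Bochner identity

$$\frac{\mathcal H}4=\sum_\sigma\sum_{\operatorname{in}(\tau)\cap\operatorname{in}(\tau')=\emptyset}\rho_\tau\rho_{\tau'}\,\chi\big(\sigma\setminus(\operatorname{in}(\tau)\cup\operatorname{in}(\tau'))\big)\,\partial_\tau F\,\partial_{\tau'}F .$$

Expand $\chi$ in terms of $\hat\chi$, and expand the disjointness condition by inclusion–exclusion. The summand at $\sigma$ becomes

$$\sum_{U\cap V=\emptyset}\hat\chi(U\cup V)\sum_{T\subseteq\sigma}(-1)^{|T|}L_{T\cup U}L_{T\cup V}.$$

The term $U=V=\emptyset$ is $\chi\cdot\big((LF)^2-\sum_rL_{\{r\}}^2+\sum_{|S|\ge2}(-1)^{|S|}L_S^2\big)$. Since $\sum_TL_{T\cup U}^2=2^{|U|}\sum_{S\supseteq U}L_S^2$, the Cauchy–Schwarz inequality and (5) bound the other terms, for good $\sigma$, by

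$$\eta\chi\sum_U(2/\alpha)^{|U|}\,2^{|U|}\sum_{S\supseteq U}L_S^2=\eta\chi\big((LF)^2+N(\sigma)\big).$$

Using (11) and $\eta\Lambda=o(1)$, we obtain

$$\frac{\mathcal H}4+\frac{\mathcal R}2\le2\sum_\sigma\chi(LF)^2+\eta\mathcal E_\chi+\omega.\tag{12}$$

Next, multiply the definition of $R_\tau$ by $\rho_\tau\chi_\tau\partial_\tau F$ and sum. Reversing each move gives

$$4\mathcal E_\chi=2\sum_{\sigma,r}p_r\tilde L_r+\sum_{\sigma,\tau}\rho_\tau\chi_\tau R_\tau\,\partial_\tau F,$$

where

$$\tilde L_r=\sum_{\tau:\,r\in\operatorname{in}(\tau)}\rho_\tau\chi_\tau\partial_\tau F=\sum_U\hat\chi(U)L_{U\cup\{r\}} .$$

For good $\sigma$, (5) gives

$$\sum_r\tilde L_r^2\le2\chi^2\sum_S2|S|\alpha^{-|S|}L_S^2\le2\chi^2N(\sigma).$$

Proposition 6.1 and $\ell^{a_0}\alpha=o(1)$ now imply that

$$\mathcal E_\chi\le O(\ell^{a_0})(\mathcal N+\mathcal H)+\omega .$$

Combine this with (11) and (12). Since $\ell^{a_0}\Lambda=o(D)$ and $\eta D=o(1)$, the remaining multiples of $\mathcal E_\chi$ are absorbed. ∎

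## 8 No Second Slow Mode

Define the positive semidefinite operator and the quadratic form

$$\mathcal S_H=-L+\theta\mathbf 1_{\mathcal B},\qquad\mathcal D(F)=\sum_{\sigma\sim\sigma'}(F(\sigma)-F(\sigma'))^2 .$$

Eigenvalues are counted with multiplicity. The first lemma improves a Rayleigh quotient of order $\theta$ to one of order nearly $\theta^2$.

**Lemma 8.1.** *If $\mathcal S_H$ has two eigenvalues that are at most $\theta/2$, then there is a two-dimensional space of functions, supported on good colorings, on which $\mathcal E(F)\le e^\ell\theta^2\|F\|^2$.*

*Proof.* Let $F$ be a unit eigenfunction with eigenvalue $\lambda\le\theta/2$, and put $m=\sum\chi F^2$. Since $LF=(\theta\mathbf 1_{\mathcal B}-\lambda)F$, Proposition 7.1 gives

$$\mathcal E_\chi+\mathcal N\le D\theta^2m+\omega.\tag{13}$$

By reversibility, $\sum_{\sigma,\tau}\rho_\tau\chi_\tau F\,\partial_\tau F=-\mathcal E_\chi\le0$. On the other hand,

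$$\sum_\tau\rho_\tau\chi_\tau\partial_\tau F=\chi\,LF+\sum_{U\ne\emptyset}\hat\chi(U)L_U .$$

For good $\sigma$, the last sum is at most $\eta\chi\sqrt{N(\sigma)}$ in absolute value. Therefore

$$\theta\sum_{\mathcal B}\chi F^2-\lambda m=\sum\chi F\,LF\le\eta\sqrt{m\mathcal N}+\omega=o(\theta)(m+1).$$

Since $\chi\le2$ outside $\mathcal B$, we have $m-2\le m/2+o(m+1)$. Thus $m\le5$.

We have $\chi\ge e^K/2$ when $20\le\Phi\le30$, so $F$ has squared norm at most $10e^{-K}$ there. Put $\tilde F=F\,\mathbf 1[\Phi\le25]$. On its support, $\chi_\tau\ge1/4$. By (13),

$$\mathcal E(\tilde F)\le4\mathcal E_\chi+n^{O(1)}e^{-K}=O(D\theta^2).$$

Apply this linear truncation to two orthonormal eigenfunctions. Every unit vector in their span has squared norm at most $1/2$ on $\mathcal B$. Its truncation consequently has squared norm at least $1/2$. ∎

**Lemma 8.2.** *Let $e$ be a real edge of $H$. There is a linear map that extends every function $F$ supported on the good colorings of $\Omega_H$ to a function $F'$ on $\Omega_{H-e}$ with $\mathcal D(F')\le e^{O(\ell^3)}\mathcal E(F)$.*

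*Proof.* Call a pair of colorings *close* if they differ on $O(\ell)$ edges. In each of the three steps below, the implicit constant is fixed.

*Close pairs in $\Omega_H$.* Suppose that $\sigma$ is good and $\sigma'$ is close to it. Choose an edge on which they differ. By Lemma 3.2, there is a path move ending at that edge whose other resources lie in $\sigma\cap\sigma'$. The same sequence of edges defines a path move in $\sigma'$. Applying these two moves removes one disagreement and creates none.

Repeating this step joins $\sigma$ to $\sigma'$ by $O(\ell)$ moves, through expanding colorings. The route stays within $O(\ell^2)$ edges of its ends. So each transition is used by at most $e^{O(\ell^3)}$ pairs, and its rate is at least $q^{-3\ell}$. The sum of $(F(\sigma)-F(\sigma'))^2$ over close pairs is thus at most $e^{O(\ell^3)}\mathcal E(F)$.

*Extension.* Write $e=uv$. For an expanding $\sigma\in\Omega_{H-e}\setminus\Omega_H$, put $c=\sigma(e_v)$. If necessary, make $c$ missing at $u$ by one path move. Then give $c$ to $e_u$. This produces a close coloring $\psi(\sigma)\in\Omega_H$. Let $\psi$ be the identity on $\Omega_H$. Set $F'=F\circ\psi$ where $\psi$ is defined, and $F'=0$ elsewhere.

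Deleting $e$ changes the first term of the bias by at most $1/s$ and does not increase the others. So the support of $F'$ has bias at most $111\alpha$, and $\psi$ is defined at every coloring close to this support. The map $\psi$ takes close pairs to close pairs, and its fibers have size $e^{O(\ell^2)}$. Hence the bound for close pairs also holds for $F'$.

*Kempe changes.* Consider a Kempe change from a coloring $\sigma$ in the support of $F'$. List the edges of its component in order as $f_1,\dots,f_m$. To define $\sigma_j$, first recolor $f_j$ and $f_m$ by at most two path moves that otherwise avoid the two Kempe colors. Then exchange the Kempe colors on $f_1,\dots,f_{j-1}$.

Every $\sigma_j$ is proper. The sequence $\sigma,\sigma_1,\dots,\sigma_m$, followed by the result of the Kempe change, consists of consecutive close pairs. Each $\sigma_j$ determines $\sigma$ and the Kempe change up to $e^{O(\ell^2)}$ possibilities. The Cauchy–Schwarz inequality along these sequences finishes the proof. ∎

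**Proposition 8.3.** *For every spanning subgraph $H$ of $G$, the second smallest eigenvalue of $\mathcal S_H$ exceeds $\theta/2$. Moreover, $\mathcal D(F)\ge\theta^{3/2}\|F\|^2$ for every $F$ with mean zero.*

*Proof.* Suppose that $\|F\|=1$ and $\mathcal D(F)\le\theta^{3/2}$. The measure $\nu=F^2$ satisfies $d(\nu)\le e^{O(\ell^2)}\theta^{3/4}$. Proposition 4.1 with $k=\ell^3$ gives $\nu(\mathcal B)\le1/4$. Also $\mathcal E(F)\le n^{O(1)}\mathcal D(F)$. Hence

$$\mathcal D(F)\le\theta^{3/2}\|F\|^2\quad\Longrightarrow\quad\langle F,\mathcal S_HF\rangle\le\tfrac\theta2\|F\|^2.\tag{14}$$

We prove the first assertion by induction on the number of real edges. If there are none, then the swaps act independently at the vertices. Label the holes, so that the state at each vertex is a permutation. Every transposition is a product of at most three swaps. Comparison with random transpositions [DS81] gives a spectral gap of at least $n^{-O(1)}>\theta$.

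Now suppose that $\mathcal S_H$ has two eigenvalues that are at most $\theta/2$, and let $e$ be a real edge. Lemmas 8.1 and 8.2 give a two-dimensional space of functions on $\Omega_{H-e}$ on which

$$\mathcal D(F')\le e^{O(\ell^3)}\theta^2\|F'\|^2\le\theta^{3/2}\|F'\|^2 .$$

By (14), $\mathcal S_{H-e}$ has two eigenvalues that are at most $\theta/2$. This contradicts the induction hypothesis.

If the second assertion failed for $F$, then (14) would apply throughout the span of $F$ and the constant function. That would contradict the first assertion. ∎

## 9 The Main Theorem

Proposition 8.3 gives only a quasipolynomial spectral gap. We now use Proposition 7.1 a second time to obtain polynomial running time.

**Lemma 9.1.** *Let $T=4DK$. If $|F|\le1$, then $\operatorname{Var}_{\mu_H}(e^{TL}F)\le e^{-K/2}$.*

*Proof.* Proposition 4.1 with $k=\ell^8$ gives $\mu_H(\mathcal B)\le e^{-2K}$. The weight $\chi$ lies in $[1/2,2]$ on typical colorings, and is at most $e^K$ everywhere. So for $F_z=e^{zL}F$, Proposition 7.1 gives

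$$\mathcal E(F_z)\le8D\|LF_z\|^2+n^{O(1)}e^{-K}|\Omega_H| .$$

Since $\frac d{dz}\mathcal E(F_z)=-2\|LF_z\|^2$, it follows that $\mathcal E(F_T)\le n^{O(1)}e^{-K}|\Omega_H|$.

Let $\bar F$ be $F_T$ minus its mean, and assume that $\bar F\ne0$. By Proposition 8.3, the Rayleigh quotients of $\mathcal S_H$ at the orthogonal functions $1$ and $\bar F$ have sum greater than $\theta/2$. The first is $\theta\mu_H(\mathcal B)\le\theta/4$. Therefore

$$\|\bar F\|^2\le\frac4\theta\big(\mathcal E(F_T)+4\theta|\mathcal B|\big)\le e^{-K/2}|\Omega_H|. \qquad ∎$$

**Lemma 9.2.** *For every real edge $e$ of $H$, we have $\mu_{H-e}(\Omega_H)\ge1/(4q)$.*

*Proof.* Write $e=uv$. Let $\sigma\in\Omega_{H-e}\setminus\Omega_H$ be typical, and put $c=\sigma(e_v)$. Consider the simple closed walks at $u$ of length $\ell+1$ that start with the step from $c$ to $\sigma(e_u)$. They have total weight at least $(1-o(1))/q^2$, and rotating along one of them produces a member of $\Omega_H$.

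From any resulting coloring, the reversed walks have total weight at most $(1+o(1))/q$. Count these switchings and use $\mu_{H-e}(\mathcal B)=o(1)$. ∎

*Proof of Theorem 1.1.* Let $H_0\subset H_1\subset\dots\subset H_m=G$ add the edges of $G$ one at a time. We can sample $\Omega_{H_0}$ directly, since its vertices are independent.

First suppose that $\varepsilon\ge e^{-K/6}$. Given a uniform member of $\Omega_{H_{i-1}}$, run the chain generated by $L$. Inspect it at times $T,2T,\dots,4qKT$, and return the first inspected coloring that belongs to $\Omega_{H_i}$.

At each stage, the subprobability measure of the runs that have not yet stopped has density at most $1$ with respect to $\mu_{H_{i-1}}$. By Lemma 9.1, after another time $T$ it is within $e^{-K/4}$ in $\ell_1$ of a multiple of $\mu_{H_{i-1}}$. By Lemma 9.2, the output is therefore within $O(qKe^{-K/4})$ of $\mu_{H_i}$ in total variation.

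These errors add over $i$. Using the simulation in Section 3.2, with a polynomial cap on the number of proposals, we sample every $\mu_{H_i}$ in time $n^{O(1)}$ with error at most $e^{-K/5}$. On failure, we output a fixed coloring supplied by Vizing's algorithm.

Now suppose that $\varepsilon<e^{-K/6}$. Use the symmetric lazy random walk on the graph $\sim$, started from such a fixed coloring. One step takes time $e^{O(\ell^2)}$. By Proposition 8.3, its spectral gap is at least $\theta^{3/2}e^{-O(\ell^2)}$. It reaches error $\varepsilon/n^{10}$ in time $e^{O(\ell^6)}\log(1/\varepsilon)$, which is polynomial in $1/\varepsilon$ because $K=\ell^7$.

In either case, erasing the dangling edges gives the required sampler. For counting, we use the usual product estimator [JVV86]:

$$|\Omega_G|=|\Omega_{H_0}|\prod_{i=1}^m\mu_{H_{i-1}}(\Omega_{H_i}).$$

Each factor is at least $1/(4q)$. Polynomially many independent samples thus estimate every factor within $1\pm\varepsilon/(4m)$, with overall success probability at least $3/4$. Finally, divide by $\prod_v(q-\deg_Gv)!/s!$. ∎
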